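\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Vv}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Connections with monodromy in a Lagrangian]{Asymptotics for connections
with monodromy in a Lagrangian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a B\'ezout theorem for the Riemann--Hilbert correspondence of a compact
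Riemann surface, in any rank. Let $W$ be an algebraic Lagrangian in the
$SL_r(\cc)$ character variety, and let $V$ be an algebraic subvariety of the same
dimension $n$ in the moduli space $M_{DR}$ of connections. If $V$ is affine, then
$V\cap W$ is discrete and the number of its points of size at most $R$ is
asymptotic to $\deg(V)\vol(W)R^n$. Both factors are positive, and $\deg(V)$ is read
off from the Higgs bundles at infinity of $V$. For arbitrary $V$ the same expression
is an asymptotic lower bound. Any two algebraic Lagrangians, one from each side of the
correspondence, meet in an infinite set.
\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

We count the points where an algebraic subvariety of the moduli space $M_{DR}$ of
connections meets an algebraic subvariety of the character variety $M_B$. Throughout,
$X$ is a compact Riemann surface of genus $g\geq 2$, the structure group is
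$G=SL_r(\cc)$ with $r\geq 2$, and $n=(r^2-1)(g-1)$. Both moduli spaces have dimension
$2n$, and we identify them as analytic spaces by the Riemann--Hilbert correspondence.
So we impose $n$ algebraic conditions on a differential equation and $n$ algebraic
conditions on its monodromy, and ask how many equations satisfy both. The classical
accessory parameter problems have this form.

The answer is governed by what happens at infinity. Simpson began the study of the
transcendence of the correspondence in \cite{transc}. In \cite{general} he followed a
line $\nabla+t\theta$ out to a general point of the boundary of $M_{DR}$, continued the
Laplace transform of its monodromy, and deduced exponential growth in all but possibly
two directions. For our problem one line at a time is not enough. We have to treat the
whole boundary uniformly, including the singular and nonreduced spectral curves, since
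we don't know in advance where a given subvariety of $M_B$ goes. Growth estimates
alone are not enough either: in several variables they don't bound the number of
solutions of a transcendental system \cite{CornalbaShiffman}.

Let $M^{\circ}$ be the locus of irreducible connections and $\Omega$ its holomorphic
symplectic form. A {\em Lagrangian} in $M_B$, or in $M_{DR}$, will mean an irreducible
closed algebraic subvariety of dimension $n$ which meets $M^{\circ}$ and on which
$\Omega$ vanishes. Examples in $M_B$ are the Schottky representations, Lagrangian
components of the locus of representations extending to a three-manifold bounded by
$X$ (see \cite{Sikora}), and for $r=2$ the representations with prescribed general
traces along a pants decomposition.

Let $M_{Hod}$ be the moduli space of $\lambda$-connections, $M_{Dol}$ its fiber at
$\lambda=0$, and $h:M_{Dol}\rightarrow B$ the Hitchin map. If $y_1,\ldots,y_r$ are the
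eigenforms determined by $b\in B$, put
$$
e(b):=\int_X\sum_j i\,y_j\wedge\overline{y}_j .
$$
Choose a continuous proper function $m\mapsto|m|\geq0$ on $M_{Hod}$, homogeneous of
degree one under scaling, vanishing only on $h^{-1}(0)$, and equal to $\sqrt{e\circ h}$
on $M_{Dol}$. We call $|p|$ the {\em size} of $p\in M_{DR}$. For example, if
$(E,\theta)$ is semistable and not nilpotent then
$|\nabla+t\theta|\sim|t|\sqrt{e(h(\theta))}$.

Suppose $V\subset M_{DR}$ is an irreducible closed algebraic subvariety of dimension
$n$. As $\lambda\rightarrow0$ the varieties $\lambda V$ tend to a cycle $\Lambda$ in
$M_{Dol}$. Define $\deg(V)$ to be the intersection number of $\Lambda$ with a general
fiber of $h$. For $W\subset M_B$, let $N(V,W;R)$ be the number of isolated points of
$V\cap W$ of size at most $R$. Points of $M^{\circ}$ are counted with their intersection
multiplicities, and other points are counted once.

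\begin{theorem}
\label{main}
Let $W\subset M_B$ be a Lagrangian. There is a number $\vol(W)$, with
$0<\vol(W)<\infty$, such that the following hold for every irreducible closed algebraic
subvariety $V\subset M_{DR}$ of dimension $n$.
\newline
(i)\, If $V$ is affine, then $V\cap W$ is discrete and
$$
\lim_{R\rightarrow\infty}R^{-n}N(V,W;R)=\deg(V)\vol(W).
$$
(ii)\, In general, $\liminf R^{-n}N(V,W;R)\geq\deg(V)\vol(W)$. If $\deg(V)>0$ then the
isolated points of $V\cap W$ are Zariski dense in $V$.
\newline
(iii)\, We have $\deg(V)>0$ if $V$ is affine, and also if $V$ is a Lagrangian.
\end{theorem}

There is no genericity assumption on $X$, $V$ or $W$. Recall that a stable bundle is
{\em very stable} if it has no nonzero nilpotent Higgs field, as is the case for a
general bundle.

\begin{corollary}
\label{examples}
Let $W\subset M_B$ be a Lagrangian, and count with multiplicities.
\newline
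(i)\, For a fixed theta characteristic, the number of opers of size at most $R$ with
monodromy in $W$ is asymptotic to $\vol(W)R^n$.
\newline
(ii)\, On a very stable bundle, the number of connections of size at most $R$ with
monodromy in $W$ is asymptotic to
$$
\prod_{j=2}^rj^{(2j-1)(g-1)}\cdot\vol(W)R^n .
$$
(iii)\, Any bundle admitting an irreducible $G$-connection admits infinitely many
nonisomorphic ones with monodromy in $W$.
\end{corollary}

The proof uses no WKB expansions. On $W$ the K\"ahler form of $M_{Hod}$ has a global
potential, and the main point is that this potential is asymptotic to the square of the
size (Theorem \ref{action}). Locally, therefore, a strictly plurisubharmonic function of
the spectral curve is close on $W$ to a pluriharmonic one. This forces $W$ to spread out
along the Hitchin fibers, so evenly that every transversal meets it equally often. A
separate argument shows that $W$ cannot concentrate over the discriminant.

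The closest earlier result that I know is due to Dumas \cite{DumasSkinning}. He proved
that for $r=2$ the opers meet the representations extending to a three-manifold in a
discrete set. His proof plays isotropy at infinity against the K\"ahler geometry of
quadratic differentials, and ours has the same two ingredients in another form. Dimakis
and Wentworth \cite{DimakisWentworth} treat discreteness for opers with real monodromy.
The question of which bundles come from Schottky representations, a special case of
(iii) above, was studied by Florentino \cite{Florentino}, following the work of Faltings
over Mumford curves \cite{Faltings}. In rank one the correspondence is an exponential
map, and there is an Ax--Schanuel theorem \cite{PilaTsimerman}. For the growth of
monodromy along rays see \cite{DumasLimits} \cite{KNPS} \cite{Mochizuki}.

Several of the tools are borrowed. The potential is a version of the Wess--Zumino--Witten
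action, and its construction is the comparison of the Chern--Simons and determinant line
bundles \cite{RSW}. Lemma \ref{path} is modeled on the Schl\"afli formula and on the
volume of representations as it appears in \cite{CCGLS}. Straightening of simplices is
the device of Gromov and Thurston, and the gluing in Lemma \ref{neighborhood} is
Richberg's.

\section{The moduli space of $\lambda$-connections}
\label{moduli}

We recall what is needed from \cite{moduli} \cite{hfnac}. Let $Q_{Hod}$ be the fine
moduli space of semistable $\lambda$-connections with group $G$ and a frame at a
basepoint. It has a good quotient $M_{Hod}$. Write $Q_{\lambda}$ and $M_{\lambda}$ for
the fibers over $\lambda$. For $\lambda\neq0$, scaling identifies $M_{\lambda}$ with
$M_{DR}$, and identifies $Q_{\lambda}$ analytically with $Q_B=Hom(\pi_1(X),G)$. Write
$V_{\lambda}$, $W_{\lambda}$ for the images of $V$, $W$ in $M_{\lambda}$. In all estimates
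$\lambda$ is real and positive, and
$$
R=1/\lambda .
$$
The quotient $\overline{M}_{DR}=(M_{Hod}-h^{-1}(0))/\Gm$ is a compactification of
$M_{DR}$, and this is why a size function exists.

The geometric invariant theory construction of $M_{Hod}$ shows that a negative power of
the determinant of cohomology of the underlying bundle descends to a very ample line
bundle $\Ll$. It is $\Gm$-equivariant. Give it a Fubini--Study metric, and put
$$
\omega:=-\kappa\,dd^c\log\|\sigma\|
$$
for $\sigma$ a local frame of $\Ll$. Here $dd^c=i\partial\overline{\partial}$, and the
constant $\kappa>0$ will be fixed in \S\ref{oneform}. Smooth functions and forms on a
singular space are restrictions from local embeddings, and integrals are computed on a
resolution. We abbreviate plurisubharmonic to psh. Our reference for positive currents
and Monge--Amp\`ere operators is \cite[Chapter III]{Demailly}.

The map $h$ is proper, and $\dim B=n$. Over the open set $B^{\rm sm}$ of smooth spectral
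curves it is smooth with connected fibers \cite{Hitchin} \cite{BNR}. The Higgs bundles
there are stable, so $\lambda$ is a submersion at these points. Every fiber of
$Q_0\rightarrow B$ has dimension at most $n+\dim G$, by \cite{Laumon} and semicontinuity.

\begin{lemma}
\label{strict}
The function $e$ is continuous on $B$ and smooth on $B^{\rm sm}$. On every bounded subset
of $B$ we have $dd^ce\geq c\,dd^c|b|^2$ for some $c>0$.
\end{lemma}
\begin{proof}
Continuity is clear. On $B^{\rm sm}$ we are integrating a smooth form over a smooth family
of curves. On the space of monic polynomials, the Levi form of $\sum|y_j|^2$ is
$\sum|\delta y_j|^2$ where the roots $y_j$ are distinct. When the roots are bounded, this
dominates a multiple of the squared variation of the coefficients. The inequality extends
across the discriminant by continuity of $\sum|y_j|^2$. Now integrate over $X$.
\end{proof}

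Every compact subset of $M_{Hod}$ is covered by a compact subset of $Q_{Hod}$. Suppose we
have a sequence of pairs $(\lambda,p)$ with $\lambda\rightarrow0$ and $|\lambda p|$ bounded.
After passing to a subsequence, we can represent $p$ by a flat connection
$$
\nabla=d+\alpha''_{\lambda}+R\,\theta_{\lambda}
$$
on the trivial smooth bundle, where the $(0,1)$-forms $\alpha''_{\lambda}$ and the
$(1,0)$-forms $\theta_{\lambda}$ converge in $\mathcal{C}^{\infty}$ to a semistable Higgs
bundle with Higgs field $\theta$. We call this a {\em convergent sequence}, and write
$e(\theta)$ for $e(h(\theta))$. The monodromy $\rho$ satisfies $\|\rho\|\leq e^{CR}$ on a
set of generators. Uniform statements will be proved by checking them on convergent
sequences.

\section{The action of a connection}
\label{oneform}

Let $\Pp=G/SU(r)$, with basepoint $o$ and distance $d(o,e^Uo)=|U|$ for $U$ hermitian. A
metric $H$ on a flat bundle is an equivariant map from the universal cover of $X$ to $\Pp$.
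In a unitary frame write $\nabla=d+A+\psi$, with $A$ antihermitian and $\psi$ hermitian.
Then $\psi$ is the derivative of $H$, and flatness says that $d_A\psi=0$ and
$F_A+\psi\wedge\psi=0$. On the space of pairs $(\nabla,H)$ define a function and a one-form
by
$$
\Ee:=2\int_X|\psi|^2,\qquad\eta:=4\im\int_X\tr(\psi\wedge\delta A).
$$
Since $d_A\psi=0$, the form $\eta$ is unchanged by a unitary change of frame depending on
the parameters.

Suppose only $H$ varies, with parameter $s$, and choose the frame so that $A_s=0$. Then
$\partial_sA=-[\psi_s,\psi]$. Thus for fixed $\nabla$,
\begin{equation}
\label{threeform}
\int\eta={\rm const}\cdot\int_{X\times[0,1]}\tr(\psi\wedge\psi\wedge\psi),
\end{equation}
the integral of the pullback of an invariant three-form on $\Pp$.

Write $A+\psi=\alpha=\alpha'+\alpha''$ according to type, and put
$\|fdz\|^2=\|fd\overline{z}\|^2=\int|f|^2\,i\,dz\wedge d\overline{z}$. Substituting
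$\psi=(\alpha+\alpha^{\ast})/2$ and $A=(\alpha-\alpha^{\ast})/2$ gives
$$
\Ee=\|\alpha'+\alpha''^{\ast}\|^2,\qquad
\eta=2\im\int\tr(\alpha\wedge\delta\alpha)+d\big(\|\alpha'\|^2-\|\alpha''\|^2\big).
$$
The cross term in $\Ee$ is $-2\im\int\tr(\alpha'\wedge\alpha'')$, so
\begin{equation}
\label{identity}
d\Ee-\eta=2\,d\|\alpha''\|^2-4\im\int\tr(\alpha'\wedge\delta\alpha'').
\end{equation}

The fiber of $\Ll$ has two norms: the Fubini--Study norm at the point $\lambda p$, and the
Quillen norm $\|\cdot\|_H$ defined by $H$. Put
$q_{\lambda}:=-\kappa\log(\|\cdot\|/\|\cdot\|_H)$. This is bounded along a convergent
sequence if $H$ is a fixed smooth metric on the trivial bundle. We use the curvature and
anomaly formulas for the Quillen norm \cite{Quillen} \cite{Donaldson} \cite{BGS}. For a
suitable choice of $\kappa$ they say the following. On a holomorphic family of forms
$\alpha$,
\begin{equation}
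\label{curvature}
dd^c\big(q_{\lambda}+2\|\alpha''\|^2\big)=\omega .
\end{equation}
A change of metric is a variation $\delta\alpha=d_{\nabla}\zeta$ with $\zeta$ hermitian and
traceless, and under it
\begin{equation}
\label{anomaly}
\delta q_{\lambda}=-4\im\int\tr(F\zeta),
\end{equation}
where $F$ is the curvature of the Chern connection $d+\alpha''-\alpha''^{\ast}$. In other
words $-q_{\lambda}$ is Donaldson's functional, which is convex along geodesics of metrics.

\begin{lemma}
\label{xi}
The form $\xi_{\lambda}:=d(\Ee+q_{\lambda})-\eta$ descends to $M^{\circ}$. Locally
$\xi_{\lambda}=d\varphi+\re\Theta$, where $dd^c\varphi=\omega$ and $\Theta$ is a holomorphic
one-form with $d\Theta$ a constant multiple of $\Omega$.
\end{lemma}
\begin{proof}
Evaluate (\ref{identity}) on a change of metric. Then
$\delta\alpha''=\overline{\partial}_E\zeta$, and we get
$$
-4\im\int\tr\big((\alpha'+\alpha''^{\ast})\wedge\overline{\partial}_E\zeta\big)
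=-4\im\int\tr\big(\overline{\partial}_E(\alpha'+\alpha''^{\ast})\,\zeta\big).
$$
Flatness gives $\overline{\partial}_E(\alpha'+\alpha''^{\ast})=-F$, so this cancels
(\ref{anomaly}). Therefore $\xi_{\lambda}$ descends. For the local form take
$\varphi=q_{\lambda}+2\|\alpha''\|^2$ and $\Theta=4i\int\tr(\alpha'\wedge\delta\alpha'')$.
\end{proof}

In particular, for fixed $\nabla$ we have $\eta=d(\Ee+q_{\lambda})$. The convexity of
$-q_{\lambda}$ then gives, for any two metrics,
\begin{equation}
\label{convex}
\Ee(H)\geq\Ee(H_1)+\int_{H_1}^H\eta-C\,\|F_{H_1}\|_{L^1}\sup_Xd(H,H_1).
\end{equation}

\section{Straight metrics}
\label{straight}

Along a path of connections of size $R$, the integral of $\eta$ could a priori be as large
as the energy, which is of order $R^2$. We show here that it is smaller if the metrics are
well chosen.

Let $T$ be a smooth triangulation of $X$ with ordered vertices. A {\em configuration} is an
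equivariant map $x$ from the vertices of the universal cover to $\Pp$. It extends to a
{\em straight metric} as follows. On a triangle whose vertices go to $x_0,x_1,x_2$, let
$x(u)$ be the geodesic from $x_1$ to $x_2$. Send the point with barycentric coordinates
$(1-t,t(1-u),tu)$ to the point with parameter $t$ on the geodesic from $x_0$ to $x(u)$. The
{\em straightening} $H^T$ of a metric $H$ is the straight metric agreeing with $H$ at the
vertices.

Straight metrics are only piecewise smooth. We can compose them with a smooth self-map of
$X$ which preserves the cells and retracts thin neighborhoods of the vertices and edges onto
them. This makes them smooth, doesn't change $\int\eta$, and changes $\Ee$ as little as we
like. So the formulas of \S\ref{oneform} apply to them.

\begin{lemma}
\label{sides}
At any point of a triangle, the derivative of a straight metric along the vector forming
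one of the sides has norm at most the length of the image of that side.
\end{lemma}
\begin{proof}
The Jacobi field $\partial_u$ vanishes at $t=0$. Its tangential part is linear in $t$, and
the norm of its normal part is convex. So the norms of $t^{-1}\partial_u$ and of
$\partial_t-(u/t)\partial_u$ are largest at $t=1$. These are the derivatives along $x_1x_2$
and $x_0x_1$. At $t=1$ their norms are $d(x_1,x_2)$ and
$|\log_{x(u)}x_1-\log_{x(u)}x_0|$, and the latter is at most $d(x_0,x_1)$ since the
curvature is nonpositive. The third side is similar.
\end{proof}

Now consider a path $s\mapsto(\rho_s,x_s)$ of representations and configurations. Choose a
lift of each triangle. Near an edge, the path is described by the six vertices of the two
chosen lifts and by the monodromy matrix relating them. We suppose that these functions of
$s$ are continuous and always belong to one fixed family definable in $\rr_{\exp}$. This is
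so when $\rho$ is constant and the vertices move along geodesics. It is also so when
$\rho_s$ belongs to a semialgebraic family of paths and a fixed lift of each vertex stays at
$o$. By o-minimality \cite{Wilkie} \cite{vdDries}, the members of a uniformly bounded
definable family of functions of $s$ have uniformly bounded variation.

\begin{lemma}
\label{path}
Suppose $T$ has $N$ triangles, and all edges have images of length at most $D$ along the
path. Then for the straight metrics $|\int\eta|\leq CND$, where $C$ depends only on the
definable family.
\end{lemma}
\begin{proof}
On the chosen lift of a triangle, write $x_0=g_0o$ with $g_0$ positive hermitian, and
$x(u)=g_0e^Uo$ with $U=U(u,s)$ hermitian. In the unitary frame $g_0e^{tU}$ we have
$$
\psi_t=U,\quad A_t=0,\quad
\psi_u=\frac{\sinh(t\ad U)}{\ad U}\,\partial_uU,\quad
A_u=\frac{1-\cosh(t\ad U)}{\ad U}\,\partial_uU .
$$
Since $A_u$ is in the image of $\ad U$, we have $\tr(UA_u)=0$. So the integrand of $\eta$ in
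this frame is
$$
4\im\tr(U\partial_sA_u)=-4\im\tr(\partial_sU\cdot A_u).
$$
Choose definably a unitary matrix $k(u,s)$ diagonalizing $U$, with eigenvalues $a_i$, and
put $a_{ij}=a_i-a_j$. In this basis, almost everywhere, the off-diagonal entries of
$\partial_sU$ are bounded by $|a_{ij}||\partial_sk|$. The integral over $t$ is therefore
bounded by a constant times
$$
|\partial_sk|\sum_{i,j}\frac{\sinh a_{ij}}{a_{ij}}\,|(\partial_uU)_{ij}|
\;\leq\;C|\partial_sk|\,d(x_1,x_2),
$$
where we used the formula for $\psi_u$ at $t=1$. The integral of $|\partial_sk|$ over $s$ is
bounded by o-minimality. So each triangle contributes at most $CD$.

We used different frames on different triangles. A unitary change of frame $v$ adds the term
$d_A(v^{-1}\partial_sv)$ to $\partial_sA$. By Stokes' formula and $d_A\psi=0$, the error we
made is a sum over the edges of terms $\pm4\im\int\tr(\psi\,v^{-1}\partial_sv)$, where now
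$v$ is the transition between the two frames along the edge. It is unitary and definable, so
each of these terms also contributes at most $CD$.
\end{proof}

Consider a convergent sequence with limiting Higgs field $\theta$. For every $\varepsilon>0$
there is a smooth metric $H_{\varepsilon}$ on the trivial bundle such that
\begin{equation}
\label{adapted}
|\theta|^2_{H_{\varepsilon}}<\sum|y_j|^2+\varepsilon
\end{equation}
at every point of $X$. Indeed, near a given point we can put the value of $\theta$ in
triangular form and rescale the basis. The left side is a convex function of the metric, so
the local choices can be patched by taking centers of mass. Along the sequence,
\begin{equation}
\label{energy}
e(\theta)\leq\lim\lambda^2\Ee(H_{\varepsilon})\leq e(\theta)+C\varepsilon ,
\end{equation}
and eventually $|\psi|\leq CR$, with $C$ independent of $\varepsilon\leq1$.

\begin{lemma}
\label{subdivide}
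Fix $T$ and a convergent sequence. Then
$$
\lim_{\varepsilon\rightarrow0}\;\limsup_{\lambda\rightarrow0}\;
\lambda^2\Big|\int_{H_{\varepsilon}^T}^{H_{\varepsilon}}\eta\,\Big|=0 ,
$$
where the integral is taken with $\nabla$ fixed.
\end{lemma}
\begin{proof}
Write $H=H_{\varepsilon}$. Let $T_0=T$, and obtain $T_{j+1}$ from $T_j$ by cutting each
triangle into four at the midpoints of its sides. Let $f:T_{j+1}\rightarrow T_j$ be a
simplicial map which fixes the old vertices and sends each midpoint to an end of its edge.
Order the vertices of $T_{j+1}$ so that $f$ is weakly increasing. Then $H^{T_j}\circ f$ is
straight for $T_{j+1}$. The linear homotopy from the identity to $f$ contributes nothing to
(\ref{threeform}), because it factors through a surface. We pass from $H^{T_j}\circ f$ to
$H^{T_{j+1}}$ by moving the vertices along geodesics. There are $O(4^j)$ triangles, and the
edges have length $O(2^{-j}R)$, so by Lemma \ref{path} this step contributes $O(2^jR)$.

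Fix a large number $K$ and stop when $K\leq2^{-J}R<2K$. The steps so far contribute
$O(R^2/K)$. Magnify a triangle of $T_J$ by the factor $R$. In an $H$-unitary frame the
connection becomes $d+\theta_0dz+o(1)$, with $\theta_0$ constant. By (\ref{adapted}) and
Schur's triangular form, $\theta_0$ is within $C\sqrt{\varepsilon}$ of a normal matrix. For a
normal matrix the corresponding map $z\mapsto e^{z\theta_0}o$ is an affine map into a flat,
and is its own straightening. Hence
$$
\sup d(H,H^{T_J})\leq C(K)\sqrt{\varepsilon}+o(1).
$$
Both metrics are $CR$-Lipschitz, by Lemma \ref{sides}, and so is the geodesic homotopy between
them at each time. By (\ref{threeform}) it contributes at most
$R^2(C(K)\sqrt{\varepsilon}+o(1))$. Let $\varepsilon\rightarrow0$ and then
$K\rightarrow\infty$.
\end{proof}

\section{Growth of the action on a Lagrangian}
\label{growth}

From now on $W\subset M_B$ is a Lagrangian. Functions on $W_{\lambda}$ are understood to be
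defined on its normalization.

\begin{theorem}
\label{action}
There are continuous functions $w_{\lambda}$ on $W_{\lambda}$ such that
$$
dd^cw_{\lambda}=\lambda^2\omega ,
$$
and such that $w_{\lambda}(m)-|m|^2\rightarrow0$ as $\lambda\rightarrow0$, uniformly for $m$
in any compact subset of $M_{Hod}$.
\end{theorem}
\begin{proof}
Let $W^{\circ}$ be the smooth part of $W\cap M^{\circ}$. By Lemma \ref{xi} the form
$\xi_{\lambda}$ is closed on $W^{\circ}$, and its periods don't depend on $\lambda$. We first
remove these periods. Take a smooth projective compactification of $W^{\circ}$ with normal
crossing boundary. By Hodge theory, every class in $H^1(W^{\circ},\rr)$ is represented by the
real part $\sigma$ of a logarithmic one-form with purely imaginary residues. Choose $\sigma$
in the class of $\xi_{\lambda}$. Locally it is a combination of forms $d\arg z_i$ plus a smooth
form, so its integral is bounded on any semialgebraic family of paths.

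Fix a base pair $(\rho_0,H)$ over $W^{\circ}$, and put
$$
\Phi_{\lambda}:=\Ee+q_{\lambda}-\int(\eta+\sigma).
$$
The integral is along any path of pairs lying over $W^{\circ}$, from the base pair to the
pair where $\Ee$ and $q_{\lambda}$ are evaluated. This is a primitive of
$\xi_{\lambda}-\sigma$, so it is a single-valued function on $W^{\circ}$ with
$dd^c\Phi_{\lambda}=\omega$.

Take a convergent sequence in $W^{\circ}$, with monodromy $\rho$. We calculate
$\Phi_{\lambda}$ at the pair $(\rho,H_{\varepsilon})$, using a path in three stages. Fix a
triangulation $T$.

The preimage of $W^{\circ}$ in $Q_B$ is a connected semialgebraic set. By semialgebraic
triviality of the norm \cite{vdDries}, there is a semialgebraic family of paths in it, joining
$\rho_0$ to each $\rho$ through representations of norm at most $\max(C,\|\rho\|)$. In the
first stage follow this path, using the straight metrics which send a fixed lift of each
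vertex to $o$. The edges have length $O(R)$, so $\int\eta=O(R)$ by Lemma \ref{path}, while
$\int\sigma=O(1)$. In the second stage keep $\rho$ fixed and move the vertices along geodesics
to reach $H_{\varepsilon}^T$. This again contributes $O(R)$. In the third stage go from
$H_{\varepsilon}^T$ to $H_{\varepsilon}$, and apply Lemma \ref{subdivide}. Since
$q_{\lambda}(H_{\varepsilon})$ is bounded, (\ref{energy}) now gives
$$
\lambda^2\Phi_{\lambda}\rightarrow e(\theta)=\lim|\lambda p|^2 .
$$

For fixed $\lambda$, the same path shows that $\Phi_{\lambda}$ is bounded on the part of
$W^{\circ}$ lying in a compact subset of $M_{DR}$. Its difference with a local potential of
$\omega$ is thus a bounded pluriharmonic function, which extends to a resolution of $W$. The
extension is constant on compact connected analytic subsets, so it descends to the
normalization. Put $w_{\lambda}=\lambda^2\Phi_{\lambda}$.
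\end{proof}

\section{Discrete energy}
\label{discrete}

To compare different values of $R$ we need a single psh function which is close to the size.

Give $X$ its hyperbolic metric. It has geodesic triangulations $T$ of arbitrarily small mesh
whose angles stay in a fixed compact subinterval of $(0,\pi/2)$ \cite{CdVMarin}. Identify
each triangle with the Euclidean triangle having the same sides, linearly on the sides. The
distortion tends to $1$ with the mesh. For an edge $vv'$ let $c_{vv'}>0$ be the sum of the
cotangents of the two opposite angles, and put
$$
\Dd_T(x):=\sum_{vv'}c_{vv'}\,d(x_v,x_{v'})^2,\qquad
N_T(\rho):=\inf_x\sqrt{\Dd_T(x)} .
$$
On a Euclidean triangle, twice the area times the trace of a quadratic form is the sum of its
values on the three sides, weighted by these cotangents. So Lemma \ref{sides} shows that the
straight metric of $x$ satisfies
\begin{equation}
\label{cotangent}
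\Ee\leq(1+\delta_T)\Dd_T(x),
\end{equation}
where $\delta_T\rightarrow0$ with the mesh.

The function $N_T$ is psh on $M^{\circ}$. Indeed, $g\mapsto d(o,go)$ is psh on $G$, being a
supremum of nonnegative combinations of the functions $\log\|\bigwedge^jg\|$. Writing
$x_v=g_vo$, it follows that $\sqrt{\Dd_T}$ is psh in $\rho$ and the $g_v$ jointly. It is
invariant under $SU(r)$ in each $g_v$. The Kiselman--Loeb minimum principle \cite{Loeb} says
that the infimum of such a function over the group variables is psh.

\begin{proposition}
\label{size}
For every $\delta>0$ there is a $T$ such that $|N_T(p)-|p||\leq\delta|p|$ for all
$p\in M^{\circ}$ of sufficiently large size.
\end{proposition}
\begin{proof}
Take $\lambda=1/|p|$, so that we are considering convergent sequences with $e(\theta)=1$.

For the upper bound use the configuration given by $H_{\varepsilon}$. Then
$\limsup\lambda^2N_T^2$ is at most
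$$
\sum_{vv'}c_{vv'}\Big(\int_{vv'}\tfrac12|\theta+\theta^{\ast}|_{H_{\varepsilon}}\Big)^2 .
$$
As the mesh tends to zero this tends to $\|\theta\|^2_{H_{\varepsilon}}\leq1+C\varepsilon$.
Finitely many metrics $H_{\varepsilon}$ serve for all the limiting Higgs bundles, by
compactness, so one choice of $T$ works for all sequences.

For the lower bound fix $T$, and let $x$ be a configuration with $\Dd_T(x)=O(R^2)$. Its edges
have length $O(R)$. Suppose first that $x$ is within $O(R)$ of the standard metric on the
trivial bundle. Apply (\ref{convex}) to its straight metric $H$ and to $H_1=H_{\varepsilon}$.
The last term is $O(R)$. The integral of $\eta$ is controlled by Lemmas \ref{path} and
\ref{subdivide}. Letting $\varepsilon\rightarrow0$ we get $\liminf\lambda^2\Ee(H)\geq1$, and
(\ref{cotangent}) gives the bound we want.

It remains to bring an arbitrary $x$ within $O(R)$ of the standard metric, lengthening each
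edge by at most $o(1)$. At each vertex choose a standard unitary frame in which
$x_v=e^{a(v)}o$, with $a(v)$ diagonal and decreasing. If $m$ is the transport along an edge in
these frames, the length of the edge is $d(o,m'o)$ where $m'=e^{-a(v)}me^{a(v')}$. Both $m$
and $m'$, and their inverses, are bounded by $e^{CR}$. Comparing singular values gives
$a(v)=a+O(R)$ for a decreasing diagonal matrix $a$ independent of $v$.

Let $L$ be a large multiple of $R$. Break the indices into blocks at the places where
$a_i-a_{i+1}>2L$. Choose a traceless diagonal matrix $c$, constant on blocks, such that $a-c$
has gaps exactly $L$ at these places. Replace $a(v)$ by $a(v)-c$, which is $O(R)$. This
replaces $m'$ by $m''=e^cm'e^{-c}$. The diagonal blocks are unchanged. Above them, the entries
of $m'$ and $m''$ are at most $e^{-L+O(R)}$, by the bound on $m$. Below them, the entries of
$m''$ are at most $e^{-L+O(R)}$, by the bound on $m'$. So, up to errors which change the
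lengths by $o(1)$, the matrix $m'$ is block triangular and $m''$ is its block diagonal part.
Passing to the diagonal part doesn't increase the length: for block triangular $m'$, the
function $t\mapsto d(o,e^{tc}m'e^{-tc}o)$ is convex and bounded for $t\geq0$, hence
nonincreasing.
\end{proof}

\section{Limit currents}
\label{currents}

We now look at the currents $\lambda^n[W_{\lambda}]$ on $M_{Hod}$. The first lemma says that
the inverse of the Riemann--Hilbert map has at most exponential derivative.

\begin{lemma}
\label{lipschitz}
On a compact subset of $Q_{Hod}$, and for $\lambda\leq1$, the norm of a tangent vector to
$Q_{\lambda}$ is at most $e^{CR}$ times its Euclidean norm in $Q_B$.
\end{lemma}
\begin{proof}
A tangent vector to $Q_B$ is a cocycle. With a partition of unity we represent it by a closed
endomorphism-valued one-form. Parallel transport over bounded distances, and its derivatives,
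are bounded by $e^{CR}$. So we get a variation of the $\lambda$-connection whose
$\mathcal{C}^1$ norm is at most $e^{CR}$ times the Euclidean norm.

It suffices to see that the norm of a tangent vector is bounded by a constant times the
$\mathcal{C}^1$ norm of any variation representing it. Otherwise there are unit vectors
$v_k\rightarrow v$, at points converging in $Q_{Hod}$, with representatives tending to zero. A
local smooth trivialization of the universal family gives other representatives
$\beta_k\rightarrow\beta$. Then $\beta_k=D_k\zeta_k+o(1)$, where $D_k$ is the sum of the
$\overline{\partial}$ operator and the $\lambda$-connection, and $\zeta_k$ vanishes at the
basepoint. If $\zeta_k$ is unbounded in the Sobolev space $L^2_2$, the elliptic estimate gives
after rescaling a nonzero endomorphism of the limit which vanishes at the basepoint. A
semistable object has no such endomorphism. So we may pass to a limit $\beta=D\zeta$. This
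says that $v=0$, a contradiction.
\end{proof}

\begin{proposition}
\label{nomass}
The currents $\lambda^n[W_{\lambda}]$ have locally bounded mass as $\lambda\rightarrow0$. If
$S$ is the limit along a sequence, and $Z\subset B$ is an algebraic hypersurface, then $S$ has
no mass on $h^{-1}(Z)$.
\end{proposition}
\begin{proof}
Let $Y_n\subset Q_B$ be the closure of the preimage of $W^{\circ}$, and let $Y_0$ be the
irreducible component of $Q_B$ containing it. Choose irreducible algebraic varieties
$Y_0\supset Y_1\supset\cdots\supset Y_n$, such that $Y_{j+1}$ is a component of the zero set
in $Y_j$ of a polynomial $f_j$ not vanishing identically on $Y_j$. Put
$S_{j,\lambda}=\lambda^j[Y_{j,\lambda}]$.

It is enough to prove the corresponding statements for $S_{n,\lambda}$ on $Q_{Hod}$. Indeed,
an irreducible orbit is closed. If it passes through a given compact set, then its volume in
a fixed neighborhood of that set is bounded below, by Lelong's inequality. Integration over
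the orbits then bounds the mass downstairs by the mass upstairs.

Work in a ball of a local embedding of $Q_{Hod}$, with Euclidean K\"ahler form $\beta$. Let
$P$ be a holomorphic function on the ball, with $|P|<1$, extending the pullback to $Q_0$ of an
equation of $Z$. We prove by induction that the $S_{j,\lambda}$ have locally bounded mass, and
that their limits $S_j$ have no mass on $\{P=0\}$. For $j=0$ we have an algebraic family of
cycles, whose limit is a cycle of dimension $2n+\dim G$ in $Q_0$. The subset of $Q_0$ where
$P=0$ has smaller dimension (\S\ref{moduli}), so the assertion holds.

Put $U_{\lambda}=\lambda\log|f_j|\cdot S_{j,\lambda}$. The Poincar\'e--Lelong formula gives
$$
S_{j+1,\lambda}\leq dd^cU_{\lambda}.
$$
We have $\lambda\log|f_j|\leq C$. For a bound in the other direction, resolution of
singularities gives $a>0$ and $N$ such that the Euclidean integral of $|f_j|^{-a}$ over
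$Y_j\cap\{\|\rho\|\leq t\}$ is $O(t^N)$. Take $t=e^{CR}$ and use Lemma \ref{lipschitz}. If
$C'$ is large enough, we find that the mass of $U_{\lambda}$ on the set $|f_j|\leq e^{-C'R}$
tends to zero. Hence the $U_{\lambda}$ have locally bounded mass, and so do the
$S_{j+1,\lambda}$. In the limit along a subsequence,
$$
S_{j+1}\leq dd^cU,\qquad-C'S_j\leq U\leq CS_j .
$$

Let $\vartheta\geq0$ be smooth on $\rr$, equal to $1$ below $-2$ and to $0$ above $-1$. Let
$\gamma$ be smooth and convex, zero below $-3$ and strictly convex on $[-2,-1]$. Write
$\vartheta_k$ and $\gamma_k$ for their compositions with $k^{-1}\log|P|$. The $\gamma_k$ are
smooth, psh and uniformly bounded, and they tend to a constant outside $\{P=0\}$. By the
inductive hypothesis and dominated convergence, $dd^c\gamma_k\wedge S_j\rightarrow0$. For a
fixed cutoff function $\chi\geq0$ we have
$$
\pm dd^c(\chi\vartheta_k)\leq C\big(dd^c\gamma_k+{\bf 1}_{|P|\leq e^{-k}}\,\beta\big).
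$$
Therefore, with $d=\dim Y_{j+1}$,
$$
\int\chi\vartheta_k\,S_{j+1}\wedge\beta^d\leq
\int U\wedge dd^c(\chi\vartheta_k)\wedge\beta^d\longrightarrow0 .
$$
This completes the induction.
\end{proof}

Let $d_{\omega}$ be the integral of $\omega^n$ over a smooth Hitchin fiber.

\begin{proposition}
\label{volume}
There is a number $\vol(W)$, with $0<\vol(W)<\infty$, such that for every $s>0$,
$$
\lim_{\lambda\rightarrow0}\lambda^n\int_{W_{\lambda}\cap\{|m|<s\}}\omega^n
=d_{\omega}\vol(W)\,s^n .
$$
\end{proposition}
\begin{proof}
Let $I_{\lambda}(s)$ denote the expression whose limit is being taken. Fix a small $\delta>0$,
and apply Proposition \ref{size} with $\delta^3$ in place of $\delta$. The function $N_T$ is
locally bounded, so it extends to a psh function on a resolution of $W$. On $W_{\lambda}$ put
$$
v=\lambda N_T,\qquad u=2sv-s^2+\delta^2s^2 .
$$
Then $u-v^2=\delta^2s^2-(v-s)^2$. By Theorem \ref{action}, for small $\lambda$ we have
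$u>w_{\lambda}$ near $|m|=s$, and $u<w_{\lambda}$ near $|m|=(1\pm3\delta)s$.

Using $\max(u,w_{\lambda})$ in the intervening shell, we get a psh function equal to
$w_{\lambda}$ for $|m|\leq(1-3\delta)s$ and to $u$ near $|m|=s$. Similarly we get one equal to
$u$ for $|m|\leq s$ and to $w_{\lambda}$ near $|m|=(1+3\delta)s$. Functions agreeing near the
boundary have the same Monge--Amp\`ere mass. Dividing by $\lambda^n$, we obtain
$$
I_{\lambda}((1-3\delta)s)\;\leq\;(2s)^n\int_{W\cap\{|p|<sR\}}(dd^cN_T)^n
\;\leq\;I_{\lambda}((1+3\delta)s).
$$
The integral in the middle increases with $R$ to a limit $A_T$ independent of $s$. It is finite
by Proposition \ref{nomass}. Thus the lower and upper limits of $s^{-n}I_{\lambda}(s)$ lie
between $2^nA_T(1+3\delta)^{-n}$ and $2^nA_T(1-3\delta)^{-n}$. Letting $\delta\rightarrow0$
shows that the limit exists and is independent of $s$.

Finally, let $z$ be affine coordinates on $M_B$. We have $\log|z|\leq C|p|+C$, so the
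difference between $N_T$ and $u'=c\log(1+|z|^2)$ tends to infinity if $c>0$ is small. Comparing
$N_T$ with $\max(N_T,u'+t)$, for large constants $t$, gives $A_T\geq\int_W(dd^cu')^n>0$.
\end{proof}

\section{Counting over the smooth spectral curves}
\label{counting}

In this section and the next, $\lambda$ runs through a sequence tending to zero along which
$\lambda^n[W_{\lambda}]$ converges to a current $S$.

Near a point $m_0$ of $h^{-1}(B^{\rm sm})$ choose holomorphic coordinates $(b,t,\lambda)$ on
$M_{Hod}$, with $b$ extending $h$ and $t\in\cc^n$. A {\em transversal at $m_0$} is a family of
graphs $t=\tau_{\lambda}(b)$, where the $\tau_{\lambda}$ are holomorphic and converge uniformly
to a function whose graph contains $m_0$.

\begin{proposition}
\label{local}
There is a measure $\mu$ on $B$ such that
$$
S=\int_B[h^{-1}(b)]\,d\mu(b).
$$
It gives no mass to algebraic hypersurfaces, and $\mu\{e\leq s^2\}=\vol(W)s^n$. For any
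transversal at $m_0$, and any continuous function $\chi(b)$ supported close enough to $h(m_0)$,
the transversal meets $W_{\lambda}$ in a finite set over the support of $\chi$ when $\lambda$
is small, and
$$
\lambda^n\sum_{W_{\lambda}\cap\{t=\tau_{\lambda}(b)\}}\chi(b)\longrightarrow\int\chi\,d\mu .
$$
\end{proposition}
\begin{proof}
Replace $t$ by $t-\tau_{\lambda}(b)$, and work in a small product of balls $D\times\Delta$
centered at $b_0=h(m_0)$ and $t=0$. Let $Y$ be the normalization of the part of $W_{\lambda}$
in this product. By Lemma \ref{strict} we can subtract from $e$ the real part of a holomorphic
polynomial, to get a smooth function $e_0$ with
$$
e_0(b_0)=0,\qquad e_0\geq c|b-b_0|^2,\qquad dd^ce_0\geq c\,dd^c|b|^2
$$
on $D$. Subtract the same real part from $w_{\lambda}$, and also subtract $\lambda^2$ times a
local potential of $\omega$. By Theorem \ref{action} this gives a {\em pluriharmonic} function
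$w_0$ on $Y$ with
$$
|e_0-w_0|\leq\delta,\qquad0<\delta=\delta(\lambda)\rightarrow0 .
$$
Choose $c_0>0$ such that $\{e_0\leq4c_0\}$ is compact in $D$.

If an irreducible component of a fiber of $t:Y\rightarrow\Delta$ meets $\{w_0\leq3c_0\}$, then
$w_0$ has a minimum on it. So $w_0$ is constant on it, and the component is compact, hence a
point. Therefore, for a continuous function $f$ on $Y$ supported in $\{w_0\leq3c_0\}$, we can
form the sum $t_{\ast}f$ over the fibers, with multiplicities. It is continuous, and it is psh
if $f$ is.

Now consider
$$
F:=\max\Big(0,\;e_0-w_0+\delta+\frac{2\delta}{c_0}(2c_0-w_0)\Big).
$$
This is psh on $Y$, and $0\leq F\leq C\delta$. It vanishes where $w_0\geq3c_0$, and
$dd^cF=dd^ce_0$ where $w_0<2c_0$.

Let $\vartheta(t)\geq0$ be a cutoff function. By Proposition \ref{nomass},
$$
\lambda^n\int_Y\vartheta\,dd^cF\wedge\omega^{n-1}
=\lambda^n\int_YF\,dd^c\vartheta\wedge\omega^{n-1}=O(\delta).
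$$
Hence $S\wedge dd^c|b|^2=0$ near $m_0$. By positivity, $S$ is there a measure times
$\prod i\,db_j\wedge d\overline{b}_j$, and since $S$ is closed, the measure is invariant under
translations in $t$. The fibers of $h$ are connected, so this gives the formula for $S$ over
$B^{\rm sm}$. By Proposition \ref{nomass} there is no mass elsewhere, nor over any other
hypersurface. The value of $\mu\{e\leq s^2\}$ comes from Proposition \ref{volume}.

Let $\chi(b)$ be smooth and supported in $\{e_0<c_0\}$. For a constant $C$ independent of
$\lambda$, both functions $CF\pm\chi$ are psh on $Y$. Let $\nu$ be a smooth radial probability
measure with compact support in $\Delta$. Since $F\geq0$, the mean value inequality gives
$$
\pm(t_{\ast}\chi)(0)\leq t_{\ast}(CF\pm\chi)(0)
\leq C\int_YF\,t^{\ast}\nu\pm\int_Y\chi\,t^{\ast}\nu .
$$
Multiply by $\lambda^n$. The first integral on the right becomes $O(\delta)$, and the second
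tends to $\int\chi\,d\mu$. Thus $\lambda^n(t_{\ast}\chi)(0)\rightarrow\int\chi\,d\mu$. The case
of continuous $\chi$ follows by approximation.
\end{proof}

\begin{corollary}
\label{offZ}
Let $V\subset M_{DR}$ be an irreducible closed algebraic subvariety of dimension $n$. There is
an algebraic hypersurface $Z\subset B$, depending only on $V$, with the following property.
Suppose $\chi$ is continuous with compact support on $M_{Hod}$, its support misses $h^{-1}(Z)$,
and its restriction to $M_{Dol}$ is the pullback of a function $\chi_B$ on $B$. Then for small
$\lambda$ all points of $V_{\lambda}\cap W_{\lambda}$ in the support of $\chi$ are isolated, and
$$
\lambda^n\sum_{V_{\lambda}\cap W_{\lambda}}\chi\longrightarrow\deg(V)\int\chi_B\,d\mu .
$$
\end{corollary}
\begin{proof}
Let $\Vv$ be the closure of $\Gm\cdot V$ in $M_{Hod}$. Extract a root of $\lambda$ and
normalize $\Vv$, so that the special fiber becomes generically reduced. The family is then
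smooth at the generic points of the special fiber. That fiber has dimension $n$ and is proper
over $B$. So there is a hypersurface $Z$, containing $B-B^{\rm sm}$, over whose complement the
family is smooth and the special fiber is finite \'etale of degree $\deg(V)$. Near
$h^{-1}(b_0)$, for $b_0\notin Z$, the cycle $V_{\lambda}$ is therefore a sum of $\deg(V)$
transversals. Apply Proposition \ref{local} and a partition of unity.
\end{proof}

\section{An upper bound for affine subvarieties}
\label{affine}

We still have to bound the number of intersection points near $Z$, where $\Lambda$ need not be
transverse to the fibers of $h$. Here we suppose that $V$ is affine.

Put $K=\{|m|^2\leq8\}$. Choose sections $f=(f_1,\ldots,f_k)$ of some power $\Ll^l$ which
generate the ideal of $\Vv$, and put $u=(\kappa/l)\log\|f\|$. Then $\omega+dd^cu\geq0$, and we
may assume that $u\leq0$ on $K$.

\begin{lemma}
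\label{neighborhood}
There is an $N$ such that, for small $\lambda$, the set $M_{\lambda}\cap K\cap\{u<1-N\log R\}$
carries a continuous function $\varphi$ with
$$
dd^c\varphi\geq\omega/2,\qquad0\leq\varphi\leq C\log R .
$$
\end{lemma}
\begin{proof}
Since $V$ is affine, there are sections $\sigma=(\sigma_1,\ldots,\sigma_{k'})$ of $\Ll^{-1}$ on
$V$ with no common zero. Extend them to $\Gm\cdot V$ by the action. Cover $K$ by finitely many
affine open sets $U_a$, and extend $\sigma$ to a tuple $\sigma^a$ of sections on
$U_a-\{\lambda=0\}$. The functions $\varphi_a=\kappa\log\|\sigma^a\|$ satisfy
$dd^c\varphi_a\geq\omega$.

The tuples $\sigma^a$ and $f$ have no common zero where $\lambda\neq0$, and
$\sigma^a-\sigma^{a'}$ lies in the ideal generated by $f$ there. By the Nullstellensatz, there
is an $N_1$ such that on compact subsets of the charts
$$
c\lambda^{N_1}-\|f\|\leq\|\sigma^a\|\leq CR^{N_1},\qquad
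\|\sigma^a-\sigma^{a'}\|\leq CR^{N_1}\|f\| .
$$
So for large $N$, on the set in question, $\varphi_a=O(\log R)$ and
$\varphi_a-\varphi_{a'}\rightarrow0$. Choose cutoff functions $0\leq\chi_a\leq1$ supported in
$U_a$, such that the interiors of the sets $\{\chi_a=1\}$ cover $K$. Fix $\varepsilon>0$ with
$\varepsilon\,dd^c\chi_a\geq-\omega/2$. Let $\varphi$ be the maximum of the
$\varphi_a+\varepsilon\chi_a$, over the indices $a$ with $\chi_a>0$, plus a multiple of
$\log R$. A given term does not achieve the maximum near the boundary of its domain, so
$\varphi$ has the required properties.
\end{proof}

\begin{corollary}
\label{discreteness}
If $V$ is affine then $V\cap W$ is discrete.
\end{corollary}
\begin{proof}
An irreducible component of positive dimension would be noncompact, since $M_B$ is affine. For
small $\lambda$ its image in $M_{\lambda}$ would contain points with $|m|$ close to $0$, and
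each irreducible piece of its intersection with $\{|m|<2\}$ would reach the boundary. On such a
piece, $w_{\lambda}-2\lambda^2\varphi$ is plurisuperharmonic and equal to $|m|^2+o(1)$. On one
of them it is nonconstant and has an interior minimum, which is impossible.
\end{proof}

\begin{proposition}
\label{upper}
If $V$ is affine, there is a constant $C_V$ with the following property. Let $\chi\geq0$ be a
smooth function on $B$ supported in $\{e\leq2\}$, and extend $\chi\circ h$ continuously to
$M_{Hod}$. Then
$$
\limsup\lambda^n\sum_{V_{\lambda}\cap W_{\lambda}\cap\{|m|\leq1\}}\chi\;\leq\;C_V\int\chi\,d\mu .
$$
\end{proposition}
\begin{proof}
By Lemma \ref{strict} there is an $A>0$ such that $\chi+Ae$ is psh. Given $\varepsilon>0$,
choose a smooth psh function $v$ within $\varepsilon/2$ of $\chi+Ae$ on $\{e\leq9\}$. Extend
$v\circ h$ to a smooth function $\tilde{v}$ near $K$, by using local holomorphic extensions of
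$h$ and a partition of unity. Two local extensions differ by a multiple of $\lambda$, so
$dd^c\tilde{v}\geq-C\lambda\omega$ on $M_{\lambda}\cap K$. On $W_{\lambda}\cap K$ put
$$
\Gamma:=\tilde{v}-Aw_{\lambda}+\varepsilon(4-w_{\lambda}).
$$
By Theorem \ref{action}, for small $\lambda$,
$$
dd^c\Gamma\geq-C\lambda\omega,\qquad
\big|\Gamma-\chi-\varepsilon(4-|m|^2)\big|\leq\tfrac34\varepsilon .
$$
Define
$$
\Gamma_1:=\max(0,\Gamma+2C\lambda\varphi),\qquad\Gamma_2:=\max(0,\Gamma+\varepsilon/2).
$$
The function $\Gamma_1$ is defined and psh on the part of $W_{\lambda}$ lying in the set of
Lemma \ref{neighborhood}. It satisfies $\Gamma_1\leq\Gamma_2$, and $\Gamma_1\geq\chi$ where
$|m|\leq1$. The function $\Gamma_2$ is supported in $\{|m|^2\leq6\}$, with
$\Gamma_2\leq\chi+6\varepsilon$ and $dd^c\Gamma_2\geq-C\lambda\omega$.

For $j\geq0$ put $u_j=\max(u,-j)$ and $\omega_j=\omega+dd^cu_j\geq0$, so that
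$\omega_0=\omega$. All the integrals below are over $W_{\lambda}$. For $j>j'$ we have
$$
\omega_j^n-\omega_{j'}^n=dd^c\big((u_j-u_{j'})\,\Sigma_{j,j'}\big),\qquad
\Sigma_{j,j'}=\sum_{i=0}^{n-1}\omega_j^i\wedge\omega_{j'}^{n-1-i},
$$
and $u_j-u_{j'}$ is nonpositive and supported in $\{u\leq-j'\}$. Take $j'=J:=N\log R$. Since
$\Gamma_1$ is psh, integration by parts gives
$$
\int_{u\leq-J}\Gamma_1\,\omega_j^n\leq\int_{u\leq-J}\Gamma_1\,\omega_J^n
\leq\int\Gamma_2\,\omega_J^n .
$$
Let $j\rightarrow\infty$. At each point of $V_{\lambda}\cap W_{\lambda}$ the measures
$\omega_j^n$ develop an atom, whose mass is a fixed positive constant times the Samuel
multiplicity of the ideal $(f)$ on $W_{\lambda}$. This multiplicity is at least one. At a point
of $M^{\circ}$ it is the intersection multiplicity of $W_{\lambda}$ with $n$ general
combinations of the $f_i$, so it is at least the intersection multiplicity with $V_{\lambda}$.
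Thus the sum in the statement is bounded by a fixed constant times $\int\Gamma_2\,\omega_J^n$.

A second integration by parts gives
$$
\int\Gamma_2\,\omega_J^n\leq\int\Gamma_2\,\omega^n
+C\lambda J\int_{|m|^2\leq6}\omega\wedge\Sigma_{J,0}.
$$
By the Chern--Levine--Nirenberg inequality and Proposition \ref{nomass}, the last integral is
$O(J^{n-1}R^n)$. So the last term is $o(R^n)$. Finally
$$
\limsup\lambda^n\int\Gamma_2\,\omega^n\leq
d_{\omega}\Big(\int\chi\,d\mu+6\varepsilon\,\mu\{e\leq6\}\Big).
$$
Let $\varepsilon\rightarrow0$.
\end{proof}

\section{Positivity of the degree}
\label{degree}

Let $P=\overline{M}_{DR}-M_{DR}$ be the divisor $\lambda=0$. It maps to the weighted projective
space $(B-\{0\})/\Gm$, of dimension $n-1$. As a rational divisor class, the restriction of $P$
to itself is the pullback of an ample class from there. In particular $P$ is nef. A power of
$\Ll$ descends to $\overline{M}_{DR}$ and is ample on the fibers of this map.

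Let $\hat{V}$ be a projective resolution of the closure of $V$, and let $D_i$ be the components
of the preimage of $P$. There is at least one, since $V$ is not compact. Put
$k=\dim h(\Lambda)$, so the image of $\bigcup D_i$ has dimension $k-1$. Then on $\hat{V}$,
$$
\deg(V)>0\iff k=n\iff P^n>0 .
$$

\begin{lemma}
\label{positive}
If $V$ is affine, or is a Lagrangian, then $\deg(V)>0$.
\end{lemma}
\begin{proof}
If $V$ is affine, its regular functions show that $P$ is big on $\hat{V}$. As it is also nef,
$P^n>0$.

Suppose $V$ is a Lagrangian, and put $\tilde{V}=\hat{V}-\bigcup D_i$. We claim that $\Ll$ has a
flat connection on $\tilde{V}$. By Lemma \ref{xi}, for a local frame $\sigma$ of $\Ll$ we can
write
$$
\xi_1+\kappa\,d\log\|\sigma\|=\re\Theta_{\sigma}
$$
with $\Theta_{\sigma}$ holomorphic. We have $\Theta_{f\sigma}=\Theta_{\sigma}+\kappa\,df/f$. So
the forms $\Theta_{\sigma}/\kappa$ define a holomorphic connection on $\Ll$ over $M^{\circ}$,
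with curvature a multiple of $\Omega$. It is flat on the part of $\tilde{V}$ over $M^{\circ}$.
Near a general point of a divisor in $\tilde{V}$, the map to $M_{DR}$ lifts to $Q_1$ after a
ramified covering, by the valuative property of good quotients. On the covering we have a
holomorphic family of connections, so formulas (\ref{identity}) and (\ref{curvature}) show that
$\Theta_{\sigma}$ is holomorphic there. It therefore extends across the general point of the
divisor, and then to all of $\tilde{V}$ by Hartogs' theorem. This proves the claim.

Consequently $c_1(\Ll)=\sum r_i[D_i]$ on $\hat{V}$, with rational $r_i$. Suppose $k<n$. Since
$P^k$ vanishes on each $D_i$, we get
$$
P^k\cdot\Ll^{n-k}=\sum r_i\,P^k\cdot\Ll^{n-k-1}\cdot D_i=0 .
$$
On the other hand, $P^k\cdot\Ll^{n-k}$ is a positive combination of the numbers
$P^{k-1}\cdot\Ll^{n-k}\cdot D$, where $D$ runs over the components of the boundary of $V$ in
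$\overline{M}_{DR}$. Such a number is zero if the image of $D$ has dimension less than $k-1$. It
is positive if the image has dimension $k-1$, because $\Ll$ is ample on the fibers. The second
case occurs, so we have a contradiction.
\end{proof}

\section{Proofs}
\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Part (iii) is Lemma \ref{positive}. For the other parts, note that $N(V,W;R)$ counts the
isolated points of $V_{\lambda}\cap W_{\lambda}$ with $|m|\leq1$. By Proposition \ref{nomass},
any sequence of values of $\lambda$ tending to zero has a subsequence along which
$\lambda^n[W_{\lambda}]$ converges. It is enough to prove the asymptotic statements along such a
subsequence. Let $\mu$ be as in Proposition \ref{local}, and $Z$ as in Corollary \ref{offZ}.
Recall that
$$
\mu\{e\leq1\}=\vol(W),\qquad\mu\{e=1\}=\mu(Z)=0 .
$$

Apply Corollary \ref{offZ} to functions $0\leq\chi\leq1$ supported in $\{|m|<1\}$, with $\chi_B$
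increasing to the characteristic function of $\{e<1\}-Z$. This gives the lower bound in (ii). If
$V'$ is a proper closed algebraic subset of $V$, its limit in $M_{Dol}$ has dimension less than
$n$. We may enlarge $Z$ to contain the image of this limit. Then for small $\lambda$ none of the
points we have just counted is in $V'$. This proves the Zariski density when $\deg(V)>0$.

Suppose $V$ is affine. Discreteness is Corollary \ref{discreteness}. Choose a smooth function
$\chi\geq0$ on $B$, supported in $\{e\leq2\}$ and at least $1$ near $Z\cap\{e\leq1\}$, with
$\int\chi\,d\mu$ as small as we like. By Proposition \ref{upper}, the points of
$V_{\lambda}\cap W_{\lambda}$ near $h^{-1}(Z\cap\{e\leq1\})$ contribute an arbitrarily small
multiple of $R^n$. By Corollary \ref{offZ}, the remaining points with $|m|\leq1$ contribute at
most $(\deg(V)\vol(W)+o(1))R^n$. Together with (ii), this proves (i).
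\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
The opers are the fiber at $\lambda=1$ of an injective $\Gm$-equivariant family
$\cc\times B\rightarrow M_{Hod}$, whose fiber at $\lambda=0$ is the Hitchin section. For a very
stable bundle $E$ with a connection $\nabla_0$, we have the injective equivariant family
$(\lambda,\theta)\mapsto(E,\lambda\nabla_0+\theta)$, where $\theta$ runs over
$H^0(End_0E\otimes\Omega^1_X)\cong\cc^n$. In each case only the origin maps into $h^{-1}(0)$, so
the map is proper, hence finite. The image $V$ of the fiber at $\lambda=1$ is therefore closed
and affine, and $\deg(V)$ is the degree of $h$ on the fiber at $\lambda=0$. For opers this is
$1$. For $E$ it is the product of the degrees of the components of $h$, of which there are
$(2j-1)(g-1)$ in degree $j$. This gives (i) and (ii).

For (iii), the irreducible connections on $E$ form an open subset of an affine space of dimension
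$n+h^0(End_0E)$, by Riemann--Roch. The automorphisms of $E$ of determinant one form a group of
dimension $h^0(End_0E)$, acting with finite stabilizers. So the image in $M_{DR}$ is an irreducible
constructible set of dimension $n$. It is isotropic, because $\delta\alpha''=0$ on it. Its closure
$V$ is a Lagrangian, and $V\cap W$ is Zariski dense in $V$ by Theorem \ref{main}. Infinitely many
of these points lie in the image.
\end{proof}

\section{Conclusion}
\label{conclusion}

Proposition \ref{size} doesn't involve $W$, and it has a consequence for the lines studied in
\cite{general}. That paper ends by suggesting that for a general Higgs field the monodromy should
grow exponentially in every direction. For $SL_r$ we obtain this uniformly over the boundary.

\begin{corollary}
\label{exponential}
Let $z$ be a system of affine coordinates on $M_B$. There are constants $c,C>0$ such that
$$
c|p|\leq\log|z(p)|\leq C|p|
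$$
for all $p\in M_{DR}$ of sufficiently large size.
\end{corollary}
\begin{proof}
The upper bound was noted in \S\ref{moduli}. The representations of least norm in their orbits form
a semialgebraic set which is proper and surjective over $M_B$. So each point of $M_B$ has a
representative whose norm is bounded by a polynomial in $|z|$. Hence $N_T\leq C\log(2+|z|)$, and
Proposition \ref{size} gives the lower bound on $M^{\circ}$. It extends to $M_{DR}$ by continuity.
\end{proof}

Several questions remain. When $V$ is not affine, Corollary \ref{offZ} still gives the exact count
away from the hypersurface $Z$, but we have no upper bound near $Z$. Some condition is needed for
discreteness, and I don't know the best one. Nor do we treat subvarieties $W$ which are not
Lagrangian, since then the potential of Theorem \ref{action} is not available.

Our formula for the constant is
$$
\vol(W)=\frac{2^n}{d_{\omega}}\lim_T\int_W(dd^cN_T)^n ,
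$$
the limit being over the triangulations of \S\ref{discrete} as the mesh tends to zero. This
involves only $W$ and the conformal structure of $X$, and it would be good to evaluate it in
examples. Finally, the measure $\mu$ describes the distribution of the spectral curves of the
intersection points, and it doesn't depend on $V$. We have shown that the masses $\mu\{e\leq s^2\}$
are independent of the sequence of values of $\lambda$, but not that $\mu$ itself is. One expects
$\mu$ to be a natural volume on a real Lagrangian cone in $B$, determined by the tropicalization of
$W$.

\end{document}
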